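\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Cyclic colorings of plane graphs with overlapping faces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We show that a plane graph with maximum face size $\Delta^*\ge 9$ has a cyclic
coloring with $\Delta^*+1$ colors if no two faces of size four or more share
more than $\max\{1,\Delta^*/170\}$ vertices. This optimal bound was known when
such faces are vertex-disjoint. For large $\Delta^*$, we also treat arbitrary
plane graphs: if such faces share at most $k\ge 1$ vertices, then
$\min\{\Delta^*+k,\lfloor 3\Delta^*/2\rfloor\}$ colors suffice. This proves
the Cyclic Coloring Conjecture and a conjecture of Borodin, Broersma, Glebov
and van den Heuvel for all sufficiently large $\Delta^*$.
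\end{abstract}

\section{Introduction}

In 1969, Ore and Plummer~\cite{ore} began the study of {\em cyclic colorings}
of plane graphs, in which the vertices of each face must get pairwise different
colors. If the largest face has $\Delta^*$ vertices, then $\Delta^*$ colors are
necessary. The Cyclic Coloring Conjecture, stated by Borodin~\cite{borodin84},
predicts that $\lfloor 3\Delta^*/2\rfloor$ colors are always enough.
It is known for $\Delta^*=3$, where it is the Four Color Theorem,
for $\Delta^*=4$~\cite{borodin84} and for $\Delta^*=6$~\cite{hebdige}.
Sanders and Zhao~\cite{sanders} proved the general bound
$\lceil 5\Delta^*/3\rceil$. Amini, Esperet and van den Heuvel~\cite{amini},
building on the work of Havet, van den Heuvel, McDiarmid and Reed~\cite{havet},
proved the bound $(3/2+o(1))\Delta^*$. A recent preprint~\cite{wegner} settles
the related conjecture of Wegner on squares of planar graphs for large maximum
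degree; we do not use it and have not compared its methods with ours.

The standard extremal examples have faces with long common boundaries.
If the three edges joining the triangles of the prism are replaced by paths
with $k$ vertices, then $\Delta^*=2k$ and $3k$ colors are needed.
Fewer colors should suffice when faces have little in common.
Let $k^*$ be the largest number of vertices shared by two faces.
Borodin, Broersma, Glebov and van den Heuvel~\cite{bbgh} proved the bound
$\max\{\Delta^*+3k^*+2,\Delta^*+14\}$ for $\Delta^*\ge 5$, and conjectured the
bound $\Delta^*+k^*$ when $\Delta^*$ and $k^*$ are large enough.
Jendrol' and Sot\'ak~\cite{jendrol} conjectured the latter bound for all
subdivisions of $3$-connected plane graphs. For $3$-connected graphs themselves,
where $k^*=2$, this is the conjecture of Plummer and Toft~\cite{plummer},
which is known for $\Delta^*\le 4$ and $\Delta^*\ge 16$; see~\cite{dvorak}.

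Because of the wheels, the best bound that one can hope for in such results is
$\Delta^*+1$. Enomoto, Hor\v n\'ak and Jendrol'~\cite{enomoto} obtained it for
$3$-connected graphs with $\Delta^*\ge 60$. Azarija, Erman, Kr\'al', Krnc and
Stacho~\cite{azarija} obtained it for all plane graphs in which the faces of size
at least four are vertex-disjoint; the case $\Delta^*=4$ is due to Kr\'al' and
Stacho~\cite{kral}.

In this paper, we show that disjointness is much more than the bound
$\Delta^*+1$ requires. The faces may touch as soon as $\Delta^*\ge 9$, and they
may share up to $\Delta^*/170$ vertices. By the subdivided prisms, the fraction
$1/170$ cannot be raised to $1/2$. We then drop the restriction on common
vertices and prove the Cyclic Coloring Conjecture and the conjectures
from~\cite{bbgh,jendrol} for all large $\Delta^*$. Small values of $\Delta^*$
remain open. In particular, our results do not replace~\cite{azarija} for
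$\Delta^*\le 8$, or~\cite{enomoto} for $\Delta^*<340$.

\section{Overview}

We begin with notation. Plane graphs may have parallel edges.
A {\em $d$-vertex} has degree $d$. The {\em size} of a face is the number of its
vertices, an {\em $\ell$-face} has size $\ell$, and a face is {\em big} if its
size is at least four. Vertices on a common face are {\em cyclic neighbors}, and
the {\em cyclic degree} of a vertex counts its cyclic neighbors.
The {\em overlap} of a plane graph is the least $k\ge 0$ such that no two big
faces share more than $k$ vertices. Our main results are the following.

\begin{theorem}
\label{thm-one}
Every plane graph with maximum face size $\Delta^*\ge 9$ and overlap at most
$\max\{1,\Delta^*/170\}$ has a cyclic coloring with $\Delta^*+1$ colors.
\end{theorem}

\begin{theorem}
\label{thm-all}
Let $G$ be a plane graph with maximum face size $\Delta^*$.
\begin{itemize}
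\item[(a)] If $\Delta^*\ge 5\cdot 10^5$, then $G$ has a cyclic coloring with
$\lfloor 3\Delta^*/2\rfloor$ colors.
\item[(b)] If $\Delta^*\ge 4\cdot 10^9$ and $G$ has overlap at most $k$, where
$k\ge 1$ is an integer, then $G$ has a cyclic coloring with $\Delta^*+k$ colors.
\end{itemize}
\end{theorem}

Theorem~\ref{thm-all} rests on an estimate that is valid for every plane graph.
For a set $X$ of faces, let $W(X)$ be the set of vertices lying on at least two
faces of $X$. Let $\Lambda(G)$ be the maximum of $\Delta^*$ and of the numbers
$2|W(X)|/(|X|-1)$ over all $X$ of odd size at least three. For such $X$, each
color appears at most $(|X|-1)/2$ times in $W(X)$. So every cyclic coloring uses
at least $\Lambda(G)$ colors, and this is nearly the truth.

\begin{theorem}
\label{thm-approx}
Every plane graph $G$ has a cyclic coloring with at most
$\Lambda+26\sqrt{\Lambda}+182$ colors, where $\Lambda=\Lambda(G)$.
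\end{theorem}

It is convenient to run the induction over a wider class of objects.
A {\em system} is a finite set of vertices with a family of subsets, called
{\em cells}, such that the bipartite incidence graph of vertices and cells is
planar. A {\em $K$-coloring} uses at most $K$ colors and gives different colors to
the vertices of each cell. In a {\em $(D,k)$-system}, all cells have size at most
$D$, and any two cells of size at least four share at most $k$ vertices.
The faces of a plane graph with maximum face size at most $D$ and overlap at most
$k$ form a $(D,k)$-system.

Throughout, $K>D\ge 9$ and $k\ge 1$ are integers. A loopless $2$-connected plane
graph without $2$-faces is {\em $(D,k,K)$-minimal} if its faces form a
$(D,k)$-system with no $K$-coloring, while every $(D,k)$-system with fewer
vertices has a $K$-coloring.

Section~\ref{sect-red} shows that it is enough to exclude minimal graphs, and
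lists configurations that they cannot contain. Overlap one is handled by
discharging in Section~\ref{sect-dis}. There we move charge along a forest,
adapting the alternating cycle argument used by Borodin~\cite{borodin90} and by
Cohen and Havet~\cite{cohen} for list edge-colorings of planar graphs with maximum
degree at least nine. Section~\ref{sect-bunch} completes the proof of
Theorem~\ref{thm-one} using bunches of parallel edges, in the spirit
of~\cite{bunches}. Section~\ref{sect-edge} proves Theorems~\ref{thm-approx}
and~\ref{thm-all} by passing to edge-colorings of multigraphs. This general
strategy appears in~\cite{amini,havet,jendrol}; we carry it out by means of an
orientation and a balanced partition.

\section{Reducible configurations}
\label{sect-red}

We first record some standard consequences of minimality.

\begin{lemma}
\label{lm-crit}
Take a $(D,k)$-system with no $K$-coloring and with the fewest vertices, and let
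$H$ be the graph joining two vertices if they lie in a common cell. Then $H$ is
connected, has minimum degree at least $K$, has no cutset that is a clique, and
has no induced even cycle consisting of $K$-vertices.
\end{lemma}

\begin{proof}
Deleting vertices from a $(D,k)$-system gives a $(D,k)$-system, so every proper
induced subgraph of $H$ is $K$-colorable. A vertex of degree less than $K$ could
be colored last. Colorings of two parts meeting in a clique, possibly empty,
could be combined after permuting colors. For the last assertion, color all
vertices off the cycle. Each vertex of the cycle has two available colors, and
even cycles can be colored from any lists of size two~\cite{erdos}.
\end{proof}

\begin{lemma}
\label{lm-exist}
If some $(D,k)$-system has no $K$-coloring, then there is a $(D,k,K)$-minimal graph.
\end{lemma}

\begin{proof}
Take such a system with the fewest vertices and draw its incidence graph in the
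plane. Discard cells with fewer than two vertices and replace each cell of size
two by an edge. Replace each larger cell by a cycle through its vertices, drawn
close to its star so that it bounds a face. By Lemma~\ref{lm-crit}, the resulting
loopless graph is $2$-connected, so all its faces are bounded by cycles. While
there is a $2$-face, delete one of its edges. Then triangulate the faces that do
not come from cells. The big faces of the final graph are distinct cells, and
vertices in a common cell are cyclic neighbors. Hence this graph is minimal.
\end{proof}

A {\em chord} of a face is an edge that joins two of its vertices and does not lie
on its boundary. The next lemma will often be used without reference.

\begin{lemma}
\label{lm-chord}
A $(D,k,K)$-minimal graph is simple, has no separating triangle, and none of its
faces has a chord.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm-crit}, one side of any cycle of length two or three contains no
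vertex. As there are no $2$-faces, the first two assertions follow.
A chord of a face $f$, together with an arc inside $f$, forms a closed curve with
vertices of $f$ on both sides. The vertices of $f$ do not form a cutset of the
graph $H$ from Lemma~\ref{lm-crit}, so one side contains only vertices of $f$.
A vertex on that side has all its cyclic neighbors on $f$, and so has cyclic
degree less than $D$. This is a contradiction.
\end{proof}

We now turn to $(D,1,D+1)$-minimal graphs. Here no two big faces share an edge.
If a $d$-vertex lies on big faces of sizes $\ell_1,\ldots,\ell_b$, then
$b\le d/2$, and Lemma~\ref{lm-crit} gives
\begin{equation}
d+\sum_{i=1}^b(\ell_i-3)\ge D+1\ge 10,\label{eq-deg}
\end{equation}
because the left side bounds the cyclic degree. Hence $d\ge 4$, and each vertex
is of one of the following kinds:
\begin{itemize}
\item an {\em A-vertex}: a $4$-vertex on exactly one big face, which has size $D$;
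\item a {\em B-vertex}: a $5$-vertex on exactly one big face, which has size at least $8$;
\item a {\em C-vertex}: a $4$-vertex on two big faces, whose sizes sum to at least $12$;
\item a {\em rich} vertex: a $5$-vertex on two big faces, whose sizes sum to at
least $11$, or a vertex of degree at least six.
\end{itemize}
An edge is {\em free} if both its faces are $3$-faces. A C-vertex has no free
edge. An A-vertex has exactly two, which lie on a common $3$-face, and its cyclic
degree is $D+1$.

The following lemma extends the reduction of two consecutive $4$-vertices
in~\cite{azarija} and uses the same idea.

\begin{lemma}
\label{lm-AB}
In a $(D,1,D+1)$-minimal graph, let $v$ be an A-vertex with big face $f$, and let
$a$ be a neighbor of $v$ along $f$. Then $a$ is not an A-vertex. If $a$ is a
B-vertex, then $v$ is the only A-vertex on $f$.
\end{lemma}

\begin{proof}
Suppose not. Put $U=\{v,a\}$ if $a$ is an A-vertex. If $a$ is a B-vertex, put
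$U=\{v,a,u\}$, where $u\ne v$ is an A-vertex on $f$. In both cases, $a$ has exactly
$|U|$ cyclic neighbors off $f$, and they are adjacent to $a$. Let $a,x,y,b$ be the
neighbors of $v$ in cyclic order. The vertex $y$ is not on $f$. It is not adjacent
to $a$, since the triangle $vay$ would separate $x$ from $b$.

Regard the edges and the big faces as cells. Remove $U$ from the cell $f$,
contract the path $yva$ into $y$, and delete $u$ if it is defined. This gives a
smaller $(D,1)$-system. A $(D+1)$-coloring of it colors all vertices outside $U$ so
that the color $\alpha$ of $y$ is on no neighbor of $a$ off $f$.

If $\alpha$ does not appear on $f$, give it to $a$. Otherwise give $a$ any
available color; there is one, as at most $(D-|U|)+|U|=D$ cyclic neighbors of $a$
are colored. Next color $u$, if it is defined, using that its cyclic neighbor $v$
is uncolored. Now $\alpha$ appears both on $y$ and on $f$, so the $D+1$ cyclic
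neighbors of $v$ use at most $D$ colors. Thus $v$ can be colored, a contradiction.
\end{proof}

Consider the graph formed by the free edges that join two A-vertices, and call
its components {\em clusters}. If $vx$ and $vy$ are two such edges, then $xy$ is an
edge, and it is free by Lemma~\ref{lm-AB}. So each cluster is a single edge or a
triangle. Its vertices lie on different big faces, because there are no chords.
Let $F$ be the bipartite graph in which each cluster is joined to the two or three
big faces containing its vertices.

\begin{lemma}
\label{lm-forest}
For a $(D,1,D+1)$-minimal graph, $F$ is a forest.
\end{lemma}

\begin{proof}
The edges of $F$ correspond to distinct A-vertices. Two A-vertices are cyclic
neighbors if and only if they have the same big face or lie in the same cluster.
Hence the edges of a cycle of $F$ would give an induced even cycle of the kind
excluded by Lemma~\ref{lm-crit}.
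\end{proof}

The last lemma of this section concerns large overlaps. It excludes three faces
resembling those of a subdivided prism.

\begin{lemma}
\label{lm-three}
Let $\kappa=\min\{k,\lfloor D/2\rfloor\}\ge 110$ and $K=D+\kappa$. In a
$(D,k,K)$-minimal graph, every set $X$ of three faces satisfies
$|W(X)|\le K-\kappa/10$.
\end{lemma}

\begin{proof}
Let $X=\{f_1,f_2,f_3\}$, $w=|W(X)|$ and $\delta=K-w$, and suppose that
$\delta<\kappa/10$. Let $p_i$ count the vertices that lie on $f_i$ and on no other
face of $X$, and put $p=p_1+p_2+p_3$. At most $k$ vertices of $W(X)$ avoid $f_i$,
so $p_i\le D-w+k$. Also $p+2w\le 3D$. Using the first inequality if $\kappa=k$ and
the second otherwise, we obtain $\delta\ge 0$ and $p\le 3\delta+1$.

Let $x$ be a vertex of degree at least three that lies on $f_1$ and $f_2$ but not
on $f_3$. As $f_2$ has no chords, some neighbor $y$ of $x$ along $f_1$ is not on
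$f_2$. For at most $2p_1$ vertices $x$, this neighbor is not on $f_3$ either.
For at most two vertices $x$ it is on $f_3$, since vertices of $f_2$ and $f_3$
cannot alternate around $f_1$. So there are at most $2p_1+2$ such vertices $x$, and
similarly for the pairs $f_2,f_3$ and $f_3,f_1$. By planarity, at most two vertices
lie on all three faces.

Let $P$ be the set of $2$-vertices in $W(X)$, and let $Z$ be the set of all other
vertices on the three faces. Then
$$|Z|\le p+(2p+6)+2\le 9\delta+11\le\kappa.$$
For each pair of faces of $X$, at least $w-D>0.9\kappa$ vertices lie on both and not
on the third face. At most $2p+2<0.6\kappa+4$ of them have degree at least three.
Thus each pair shares a vertex of $P$, and $X\cup P$ induces a connected subgraph
of the incidence graph. Contracting it deletes $P$ and replaces the three faces by
the single cell $Z$. Since $|Z|\le\kappa$, we obtain a smaller $(D,k)$-system.
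Take a $K$-coloring of it; the vertices of $Z$ get distinct colors.

It remains to choose distinct available colors for the vertices of $P$. We verify
Hall's condition for a nonempty set $S\subseteq P$. If $S$ lies on a single face of
$X$, then $|S|\le D\le K-|Z|$, and all colors absent from $Z$ are available.
Otherwise $S$ contains a vertex shared by each of the three pairs. A color that is
unavailable to all of $S$ then appears on a vertex of $Z\cap W(X)$. So at least
$K-(w-|P|)\ge|P|$ colors are available to some vertex of $S$. The coloring
therefore extends, a contradiction.
\end{proof}

\section{Discharging phase}
\label{sect-dis}

Suppose that $G$ is $(D,1,D+1)$-minimal. Give charge $d-6$ to each $d$-vertex,
$2\ell-6$ to each $\ell$-face, and zero to each cluster. By Euler's formula, the
charges sum to $-12$.

A vertex is {\em poor} if it is an A-vertex, or a C-vertex on a face of size four
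or five. Each poor vertex lies on exactly one face of size at least seven.
Root each component of the forest $F$ at a face. Then a cluster has one child if it
is an edge and two children if it is a triangle, and each face has at most one
parent. Charge is moved by four rules.

\begin{description}
\item[Rule 1]
A big face sends to each of its vertices $1/2$ if its size is four, $3/4$ if its
size is five, and $1$ otherwise.
\item[Rule 2]
Let $uv$ be an edge of an $\ell$-face $f$, $\ell\ge 7$, and let $uvx$ be the $3$-face
at this edge. Put $\sigma=1/8$ if $\ell=7$ and $\sigma=1/4$ otherwise. If exactly
one of $u$ and $v$ is poor, it receives $\sigma$ from $f$. If both are poor, one
receives $\sigma$ from $f$ and the other receives $\sigma$ from $x$.
\item[Rule 3]
Let $v$ be an A-vertex with big face $f$, let $vx$ be a free edge, and let $vxa$ be
the $3$-face with $va$ on $f$. Then $v$ receives $1/4$
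\begin{itemize}
\item[(a)] from $x$, if $x$ is rich;
\item[(b)] from the big face at $ax$, if $x$ is a B-vertex and $ax$ is not free;
\item[(c)] from $a$, if $x$ is a B-vertex, $ax$ is free and $a$ is rich;
\item[(d)] from $f$, if $x$ and $a$ are B-vertices and $ax$ is free;
\item[(e)] from its cluster, if $x$ is an A-vertex.
\end{itemize}
\item[Rule 4]
A cluster receives $1/2$ from its child if it is an edge, and $3/4$ from each child
if it is a triangle.
\end{description}

Exactly one case of Rule 3 applies, because C-vertices have no free edges and $a$
is not an A-vertex by Lemma~\ref{lm-AB}. A cluster sends $1/2$ for each of its
edges, so it ends with charge zero. We examine the vertices next.

\begin{lemma}
\label{lm-vertex}
Every vertex ends with non-negative charge.
\end{lemma}

\begin{proof}
We first show that only rich vertices send charge. This is clear for Rule 3.
Suppose that $x$ sends charge by Rule 2. By Lemma~\ref{lm-AB}, one of $u$ and $v$,
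say $v$, is a poor C-vertex. The edge $vx$ then lies on a face of size four or five,
so $x$ is neither an A-vertex nor a B-vertex. If $x$ were a C-vertex, the edge $ux$
would lie on a face of size at least seven other than $f$, and $u$ would not be
poor. So $x$ is rich.

A B-vertex receives $1$, and a C-vertex that is not poor receives $2$.
A poor C-vertex receives $1/2+1+2\cdot 1/4$ if it lies on a $4$-face, and at least
$3/4+1+2\cdot 1/8$ if it lies on a $5$-face. An A-vertex receives $1+4\cdot 1/4$.
All these vertices end with non-negative charge.

Let $z$ be a rich $d$-vertex, and let $r$ be the amount it receives by Rule 1.
Each payment of $z$ is at most $1/4$. Assign a payment by Rule 2 to the edge from
$z$ to a poor C-vertex as above, which lies on a face of size four or five.
Assign a payment by Rule 3(a) to the free edge $zv$, and a payment by Rule 3(c) to
the edge $zv$, which lies on a $D$-face. No edge is assigned twice, so $z$ sends at
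most $d/4$.

If $d\ge 8$, then $d-6\ge d/4$. If $d=7$, then (\ref{eq-deg}) gives $r\ge 1$, which
is enough. If $d=6$ and $z$ lies on at least two big faces, then (\ref{eq-deg}) gives
$r\ge 3/2$, which is enough too. If $d=6$ and $z$ lies on only one big face, then that
face has size at least seven, $r=1$, and $z$ sends nothing by Rule 2. Each of the
four free edges at $z$ accounts for at most one payment: by Rule 3(a) if it leads to
an A-vertex, and by Rule 3(c) if it leads to a B-vertex. So $z$ sends at most $1$.

Finally, let $d=5$. The sizes of the two big faces at $z$ sum to at least $11$, so
$r\ge 3/2$, and we must show that $z$ makes at most two payments. There is one free
edge $zt$ at $z$, and one $3$-face $zuv$ at $z$ that avoids $t$. Rule 2 takes nothing
from $z$ for the edge $uv$, as otherwise $u$ and $v$ would be poor C-vertices and both
big faces at $z$ would have size at most five. So a payment by Rule 2 requires $t$ to
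be poor, that is, an A-vertex. There is at most one such payment, because at most
one big face at $z$ has size four or five. Rule 3(a) applies at most once, and only
if $t$ is an A-vertex. Rule 3(c) applies at most twice, and only if $t$ is a B-vertex.
Hence $z$ makes at most two payments.
\end{proof}

It remains to examine the faces.

\begin{lemma}
\label{lm-face}
Every face ends with non-negative charge.
\end{lemma}

\begin{proof}
Let $f$ be an $\ell$-face. For $\ell=3,4,5,6,7$, it sends at most
$0$, $2$, $15/4$, $6$, $63/8$, respectively, which does not exceed $2\ell-6$.

Let $\ell\ge 8$. In Rule 3(b), neither end of $ax$ is poor, since $x$ is a B-vertex
and $a$ lies on two faces of size at least eight. Thus Rules 2 and 3(b) together take
at most $1/4$ from $f$ for each of its edges. After these rules and Rule 1, the
charge of $f$ is at least $3\ell/4-6\ge 0$.

Rules 3(d) and 4 apply only if $\ell=D\ge 9$, in which case at least $3/4$ is left.
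This covers Rule 4 if Rule 3(d) takes nothing from $f$. Otherwise, by
Lemma~\ref{lm-AB}, $f$ has a unique A-vertex $v$, and a free edge at $v$ leads to a
B-vertex. Either $v$ is in no cluster and $f$ sends at most $1/4+1/4$, or the cluster
of $v$ is a single edge and $f$ sends at most $1/4+1/2$.
\end{proof}

Since the total charge is negative, Lemmas~\ref{lm-vertex} and~\ref{lm-face} give
the following.

\begin{theorem}
\label{thm-k1}
No graph is $(D,1,D+1)$-minimal for $D\ge 9$.
\end{theorem}

\section{Faces with small overlaps}
\label{sect-bunch}

In this section, we find a face with many vertices that can be recolored
simultaneously. Together with Lemma~\ref{lm-exist} and Theorem~\ref{thm-k1}, the
next result proves Theorem~\ref{thm-one}.

\begin{theorem}
\label{thm-small}
No graph is $(D,k,D+1)$-minimal for $k\ge 2$ and $D\ge 170k$.
\end{theorem}

\begin{proof}
Suppose that $G$ is such a graph. Call a face {\em huge} if its size exceeds $33k$.
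A huge face shares at most $k$ vertices with any other face; for $3$-faces this
holds because there are no chords and $k\ge 2$.

Place a new node inside each huge face and join it by {\em spokes} to the vertices
of the face. We denote this node and the face by the same letter. For each vertex
lying on a huge face, choose one such face as its {\em anchor} and contract the
corresponding spoke. Every other vertex is its own anchor. An edge of $G$ whose ends
have the same anchor lies on the boundary of that anchor, since it is not a chord.
It becomes a loop bounding a face, and we delete it.

We obtain a connected loopless plane multigraph $Q$ on the $n$ anchors. Here $n\ge 2$,
since the vertices of $G$ do not all lie on one face. Each face of $Q$ comes either
from a face of $G$ that is not huge, or from a triangle inside a huge face. In the
latter case, its boundary contains a spoke.

Repeatedly merge two distinct edges of $Q$ that bound a face of length two. The
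result is a single edge or has no face of length two, so it has fewer than $3n$
edges. Each of them represents a {\em bunch}: a sequence of parallel edges of $Q$ in
which any two consecutive edges bound a face. These faces are the {\em inner faces}
of the bunch, and all other faces of $Q$ are {\em gaps}. Some anchor $h$ is an end of
at most five bunches, and is thus incident with at most five gaps. Call the other
ends of these bunches the {\em partners} of $h$. We need one property of bunches.
\begin{itemize}
\item[$(*)$] No three consecutive edges of a bunch are edges of $G$ with a common end in $G$.
\end{itemize}
Indeed, let $zy_1$, $zy_2$, $zy_3$ be such edges. The vertices $y_i$ are distinct, so
their common anchor $g$ is a face. Each of the two inner faces between these edges is
a face of $G$ bounded by two of them and a path on $g$. Hence $y_2$ is a $3$-vertex
whose only cyclic neighbor off $g$ is $z$. Its cyclic degree is at most $D$, contrary
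to Lemma~\ref{lm-crit}.

Suppose first that $h$ is a vertex of $G$, so it lies on no huge face. By $(*)$, each
bunch at $h$ has at most one inner face, and this face has at most $k$ vertices other
than $h$. Each gap at $h$ has size at most $33k$. So the cyclic degree of $h$ is at
most $5k+165k\le D$, a contradiction.

Hence $h$ is a huge face. If a vertex of $h$ lies on another huge face, then one of
its spokes shows that it lies on a partner of $h$. There are at most $5k$ such
vertices. Of the remaining vertices of $h$, at most $5k$ lie on a gap that is a face
of $G$. Let $U$ consist of all other vertices of $h$, so that $|U|>23k$.

Let $x\in U$. All faces of $G$ at $x$ other than $h$ are inner faces. The edges at $x$
that are not on the boundary of $h$ survive in $Q$. Hence these faces belong to one
bunch $B(x)$, and by $(*)$ there are at most three of them. It follows that $x$ has at
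most $3k$ cyclic neighbors off $h$, all anchored at the other end of $B(x)$.

Now fix a bunch $B$ between $h$ and a partner $g$, and a vertex $y$ off $h$ with anchor
$g$. We claim that at most four inner faces of $B$ are faces of $G$ containing $y$.
If both edges at $y$ on such a face were deleted as loops, then $y$ is a $2$-vertex and
the claim is clear. Otherwise each such face is incident with an edge of $B$ at $y$.
The edges of $Q$ that come from edges and spokes at $y$ are consecutive around $g$, and
so are the edges of $B$. Thus the edges of $B$ at $y$ form one interval of $B$, or two
intervals at the two ends of $B$. They are not spokes, as $y$ is not on $h$, so each
interval has at most two edges by $(*)$. This proves the claim. Consequently, $y$ is a
cyclic neighbor of at most $4k$ vertices $x\in U$ with $B(x)=B$.

By minimality, we can color all vertices outside $U$ with $D+1$ colors. The set $L$ of
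colors absent from $h$ has size at least $|U|+1$. Say that a color is {\em blocked} at
$x\in U$ if it appears on a cyclic neighbor of $x$ off $h$. At most $3k$ colors are
blocked at each vertex. Vertices with the same anchor have distinct colors, so each
color is blocked at no more than $5\cdot 4k=20k$ vertices.

If we cannot give the vertices of $U$ distinct unblocked colors from $L$, then Hall's
theorem yields a nonempty set $S\subseteq U$ such that at least
$|L|-|S|+1\ge|U|-|S|+2$ colors are blocked at every vertex of $S$. Then $|S|\le 20k$
and $|U|-|S|+2\le 3k$, contrary to $|U|>23k$. So the coloring extends to $G$, which is
the final contradiction.
\end{proof}

\section{Edge-coloring phase}
\label{sect-edge}

We use two published results. The first is due to Hakimi~\cite{hakimi}: if every
subgraph with $n$ nodes of a graph has at most $rn$ edges, where $r$ is an integer, then
the graph has an orientation with all out-degrees at most $r$. The second is the
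Goldberg--Seymour Conjecture, proved by Chen, Jing and Zang~\cite{chen}: every loopless
multigraph $M$ has a proper edge-coloring with
$\max\{\Delta(M)+1,\lceil\Gamma(M)\rceil\}$ colors. Here $\Delta(M)$ is the maximum
degree, and $\Gamma(M)$ is the maximum of $2e(X)/(|X|-1)$ over all sets $X$ of nodes of
odd size at least three, where $e(X)$ counts the edges with both ends in $X$.

\begin{proof}[Proof of Theorem~\ref{thm-approx}]
The incidence graph of the vertices and faces of $G$ is simple, bipartite and planar,
so it has an orientation with out-degrees at most two. Let a vertex $v$ lie on a face
$f$. We say that $f$ {\em owns} $v$ if their edge is directed towards $f$, and that $v$
is a {\em guest} of $f$ otherwise. Each vertex has at most two owners, and each face
has at most two guests.

Let $J$ be the graph on $V(G)$ that joins two vertices if they lie on a common face and
at least one of them is a guest of that face. The edges joining two guests of the same
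face form a planar graph. Each other edge joins a vertex $v$ to a guest of an owner of
$v$, and there are at most four such guests for each $v$. Hence every subgraph of $J$
with $n\ge 1$ vertices has fewer than $7n$ edges. So $V(G)$ can be ordered in such a
way that each vertex has at most $13$ earlier neighbors in $J$.

Let $M$ be the multigraph whose nodes are the faces of $G$ and whose edges are the
vertices with two owners, each joining its owners. It is planar. Call the set of all
edges between two adjacent nodes a {\em parallel class}, and orient the parallel classes
so that at most three leave each node. The {\em leader} of a vertex with two owners is
the head of its parallel class. The leader of a vertex with one owner is that owner.

Put $s=\lceil\sqrt{\Lambda}\rceil$. For each face, list the vertices that it leads,
keeping each parallel class consecutive. Cut the list into {\em blocks} of $s$
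consecutive vertices, the last block being possibly shorter. Each vertex without an
owner forms a block by itself. Going through the vertices in the order above, we can
greedily partition $V(G)$ into sets $V_1,\ldots,V_{s+13}$ that are independent in $J$
and contain at most one vertex of each block. Indeed, at most $13+(s-1)$ sets are
forbidden at each step.

Fix $i$, and let $M_i$ consist of the edges of $M$ that belong to $V_i$. A parallel class
of size $m$ meets at most $m/s+2$ blocks, so it has at most $m/s+2$ edges in $M_i$.
A face that leads $t$ vertices leads at most $t/s+1$ vertices of $V_i$, and the other
vertices that it owns lie in at most three parallel classes. Thus each face owns at
most $\Delta^*/s+7$ vertices of $V_i$. A set $X$ of $n\ge 3$ faces spans at most $|W(X)|$
edges of $M$, in at most $3n-6$ parallel classes. So it spans at most $|W(X)|/s+6n-12$
edges of $M_i$. We conclude that
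$$\Delta(M_i)\le\Lambda/s+7\qquad\mbox{and}\qquad\Gamma(M_i)\le\Lambda/s+12.$$

Therefore $M_i$ has a proper edge-coloring with $N=\lfloor\Lambda/s\rfloor+13$ colors.
Each face owns fewer than $N$ vertices of $V_i$, so we can greedily color the vertices
of $V_i$ with at most one owner, keeping the colors of vertices with a common owner
distinct. Since $V_i$ is independent in $J$, any two of its vertices on a common face are
both owned by that face, and thus have different colors. Using disjoint sets of colors
for the sets $V_i$, we obtain a cyclic coloring of $G$ with at most
$$(s+13)(\Lambda/s+13)\le\Lambda+26\sqrt{\Lambda}+182$$
colors.
\end{proof}

In a minimal graph, $\Lambda$ is far enough below the number of colors to absorb the
error term.

\begin{theorem}
\label{thm-large}
Let $\kappa=\min\{k,\lfloor D/2\rfloor\}$ and $K=D+\kappa$. If $\kappa\ge 340\sqrt{D}$,
then no graph is $(D,k,K)$-minimal.
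\end{theorem}

\begin{proof}
Suppose that $G$ is such a graph. The assumption forces $\sqrt{D}\ge 680$. We claim that
$\Lambda(G)\le K-\kappa/10$. Sets of three faces are covered by Lemma~\ref{lm-three}, so
let $X$ be a set of $n\ge 5$ faces and put $\gamma=2|W(X)|/(n-1)$.

Since $2|W(X)|\le nD$, we have $\gamma-D\le D/4$ and $\gamma-D\le\gamma/n$. Choosing two
faces of $X$ at each vertex of $W(X)$ gives a planar multigraph on $X$ with
multiplicities at most $k$. Hence $|W(X)|\le(3n-6)k$, and
$$\gamma-D\le\frac{(6n-12)k}{n(n-1)}\le 0.9k.$$
As $D/4\le 0.9\lfloor D/2\rfloor$, we get $\gamma\le D+0.9\kappa$, which proves the claim.

In particular, $\Lambda(G)\le 3D/2$. By Theorem~\ref{thm-approx}, $G$ has a cyclic
coloring with at most
$$K-\kappa/10+26\sqrt{3D/2}+182\le K-\kappa/10+34\sqrt{D}\le K$$
colors, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-all}]
Put $D=\Delta^*$. For (a), apply Lemma~\ref{lm-exist} and Theorem~\ref{thm-large} with
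$k=D$, noting that $\lfloor D/2\rfloor\ge 340\sqrt{D}$ for $D\ge 5\cdot 10^5$.
For (b), Theorem~\ref{thm-one} covers the case $k\le D/170$. Otherwise
$\kappa>D/170\ge 340\sqrt{D}$, and Lemma~\ref{lm-exist} and Theorem~\ref{thm-large} give
a cyclic coloring with $D+\kappa\le D+k$ colors.
\end{proof}

\section{Final remarks}

It is natural to ask whether Theorem~\ref{thm-all}(b) holds for all $\Delta^*$. We have
not been able to decide this. A positive answer would include the conjecture of Plummer
and Toft, and for $k=1$ the remaining cases are $4\le\Delta^*\le 8$.

The bound $\Delta^*+1$ does not extend to all $3$-connected graphs with $\Delta^*\ge 5$.
Truncate every vertex of the triangular prism, and contract the three edges that
originally joined its two triangles. The result is a $3$-connected plane graph with $15$
vertices, six $3$-faces and five $6$-faces, in which each vertex lies on exactly two
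$6$-faces. Every color can be used at most twice, so $8=\Delta^*+2$ colors are needed.
The authors of~\cite{dvorak} remark that they know of no such example with $\Delta^*>4$.

\end{document}
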